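\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}

\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\iocr}{iocr}
\DeclareMathOperator{\cw}{cw}
\DeclareMathOperator{\uncut}{uncut}

\begin{document}

\title{The Crossing Number Has No Constant-Factor Approximation,\\ Even for Cubic Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The crossing number $\cro(G)$ of a graph $G$ is the least number of crossings in a drawing of $G$ in the plane. Whether it can be approximated within a constant factor in polynomial time is a long-standing question in Graph Drawing. The known hardness result excludes only some factor larger than~$1$.

We answer the question in the negative, even for triconnected cubic graphs. Unless P $=$ NP, there is no constant $r$ for which a polynomial-time algorithm draws every such graph with at most $r\cdot\cro(G)$ crossings, or even with at most $r\cdot(\cro(G)+|V(G)|)$ crossings. The proof uses drawings of clustered graphs in which only edge-edge crossings are allowed. We show that an algorithm with ratio $\rho$ yields an algorithm with ratio $O(\sqrt{\rho})$ for the carving-width of cubic graphs, which Bonnet recently proved hard to approximate within any constant.

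For graphs of unrestricted degree we give a second reduction, from {\sc Min-UnCut}, that loses only a factor $1+\varepsilon$ in the ratio. Combined with the recent hardness result for that problem, it also excludes constant-factor approximations for the pair, the odd, and the independent odd crossing number.
\end{abstract}

\noindent\textsf{crossing number, clustered graphs, hardness of approximation}

\section{Introduction}

Crossing minimization is one of the oldest problems in Graph Drawing (see~\cite{schaefer} for a survey). In a \emph{drawing} of a graph $G$ the vertices are points of the plane and the edges are curves between them. The \emph{crossing number} $\cro(G)$ is the least number of crossings in a drawing of $G$. An algorithm has \emph{ratio} $r$ if it always returns a drawing with at most $r\cdot\cro(G)$ crossings.

Computing the crossing number is NP-hard~\cite{gj}, also for cubic graphs~\cite{hlineny,pss}. Polynomial-time approximation algorithms have been designed in several settings, mostly for graphs of bounded degree:

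\begin{itemize}
\item Counting the $n$ vertices together with the crossings. The quantity $\cro(G)+n$ can be approximated within $O(\log^2 n)$ by recursive separation~\cite{bl,lr,egs,arv}.
\item Restricting the structure of the graph. Constant ratios are known for graphs that become planar after the removal of one edge or one vertex~\cite{cm,chm}.
\item Accepting a larger ratio. Chuzhoy and Tan~\cite{ct} gave a randomized algorithm with ratio $n^{o(1)}$.
\end{itemize}

Much less is known about lower bounds. The reduction of Garey and Johnson~\cite{gj} starts from {\sc Minimum Linear Arrangement}. Hence, the result of Amb\"uhl, Mastrolilli, and Svensson~\cite{ams} on that problem excludes an approximation scheme, under an assumption stronger than P $\neq$ NP. Cabello~\cite{cabello} proved that some ratio $r_0>1$ is NP-hard to achieve, even for cubic graphs. To our knowledge, this is the best lower bound in the literature. It leaves open whether some constant ratio can be achieved.

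In this paper we show that no constant ratio can be achieved unless P $=$ NP. We start from two results that appeared as preprints in 2026 and that we use as black boxes: the hardness, within any constant factor, of {\sc Min-UnCut}~\cite{openai} and of carving-width~\cite{bonnet}. Our reductions do not depend on them.

The main difficulty is the bound on the degree. Bonnet's result~\cite{bonnet} covers {\sc Minimum Linear Arrangement} too, so for unrestricted degrees the reduction of~\cite{gj} is another natural way to import it. However, that reduction stores the solution in the order of the edges around vertices of very high degree. The known way of making a graph cubic replaces each vertex with a rigid wall~\cite{pss,cabello}, which fixes that order in advance.

Our approach shares some tools with the work of Angelini, Da~Lozzo, Di~Battista, Frati, Patrignani, and Roselli~\cite{relaxing} on relaxations of clustered planarity. They distinguish several kinds of crossings in a drawing of a clustered graph and tolerate only some of them. They separate the kinds by replicating parts of the graph $m$ times, so that some crossings cost about $m^2$ and others only about $m$. We use replication to make the crossings inside the smallest clusters negligible. The crossings that remain are governed by the number of edges that leave the clusters. As a result, a good drawing reveals a good cluster hierarchy.

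Our results are the following; see also Table~\ref{tab:results}.

\begin{enumerate}
\item In Section~\ref{se:upper} we associate a graph $H$ of maximum degree three with a graph $R$ and a set $T$ of its vertices. We turn any cluster hierarchy of $R$ in which few edges leave each cluster into a drawing of $H$ with few crossings.
\item In Section~\ref{se:lower} we extract from any drawing of $H$ with few crossings a small cut of $R$ that splits $T$.
\item In Section~\ref{se:complexity} we prove that:
\begin{itemize}
\item an algorithm that draws triconnected cubic graphs with at most $\rho\cdot(\cro(G)+n)$ crossings yields an $O(\sqrt\rho)$-approximation for the carving-width of cubic graphs, so $\rho$ cannot be a constant unless P $=$ NP;
\item even estimating the crossing number of these graphs within a constant factor, without producing a drawing, is impossible unless NP $=$ coNP;
\item for unrestricted degrees, every parameter between the independent odd crossing number and the crossing number is as hard to approximate as {\sc Min-UnCut}, up to a factor $1+\varepsilon$.
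\end{itemize}
\end{enumerate}

\begin{table}[tb]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
graphs & objective & excluded ratios & reference\\
\hline\hline
cubic & $\cro$ & some $r_0>1$ & \cite{cabello}\\
\hline
triconnected cubic & $\cro$, and also $\cro+n$ & every constant & Cor.~\ref{co:cubic}\\
\hline
all & any parameter between $\iocr$ and $\cro$ & every constant & Cor.~\ref{co:variants}\\
\hline
\end{tabular}
\caption{Ratios that no polynomial-time algorithm achieves unless P $=$ NP.}
\label{tab:results}
\end{table}

Several tools that we use are classical. Counting crossings along a recursive decomposition goes back to~\cite{bl,egs}. Obtaining a cut from a separator of a drawing is due to Leighton~\cite{leighton}. The top-down construction of a decomposition from cuts follows Robertson and Seymour~\cite{rs}.

Definitions and the results that we rely on are collected in Section~\ref{se:preliminaries}. Section~\ref{se:conclusions} lists open problems.

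\section{Preliminaries}\label{se:preliminaries}

All graphs are finite and simple. In a drawing, no edge passes through a vertex, and two edges have finitely many common interior points. Each such point is a proper crossing and lies on no third edge.

The \emph{planarization} of a drawing $\Gamma$ is the plane graph obtained by turning each crossing into a vertex. Algorithms represent drawings by their planarizations. The \emph{size} $\nu(\Gamma)$ is the number of vertices of the planarization. Thus, the least size of a drawing of $G$ is
\[
\nu(G)=\cro(G)+|V(G)|.
\]

Two edges are \emph{independent} if they have no common endvertex. An \emph{odd pair} of a drawing is a pair of independent edges that cross an odd number of times. The \emph{independent odd crossing number} $\iocr(G)$ is the least number of odd pairs in a drawing of $G$. The pair, odd, algebraic, and independent crossing numbers all lie between $\iocr(G)$ and $\cro(G)$; see~\cite{pt,schaefer}.

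We need two classical facts.

\begin{fact}[Lipton and Tarjan~\cite{lt}]\label{fa:separator}
Consider a planar graph with $\nu$ vertices, which have non-negative weights of total $w$. In polynomial time the vertices can be partitioned into sets $A$, $B$, and $S$ such that no edge joins $A$ and $B$, each of $A$ and $B$ has weight at most $2w/3$, and $|S|\leq\sqrt{8\nu}$.
\end{fact}

\begin{fact}[van Kampen~\cite{vk}, Hanani~\cite{hanani}]\label{fa:k5}
In every drawing of $K_5$, the total number of crossings between independent edges is odd.
\end{fact}

Fact~\ref{fa:k5} also holds if edges cross themselves, as a self-crossing can be removed locally without affecting any other crossing.

\subsection{Clusters and cuts}

Let $R$ be a graph and let $X\subseteq V(R)$. An edge \emph{leaves} $X$ if exactly one of its endvertices is in $X$. We write $\delta_R(X)$, or just $\delta(X)$, for the number of such edges.

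An \emph{inclusion tree} of $R$ is a rooted tree whose leaves are the vertices of $R$. The set of leaves below a node is a \emph{cluster}. The \emph{width} of the tree is the maximum of $\delta(X)$ over its clusters $X$. The \emph{carving-width} $\cw(R)$ is the least width of a binary inclusion tree of $R$~\cite{st}.

\begin{definition}
Let $T\subseteq V(R)$ be a set of vertices, called \emph{terminals}. A set $X\subseteq V(R)$ is \emph{sparse} if
\[
\delta_R(X)<\min\{|T\cap X|,\,|T\setminus X|\}.
\]
\end{definition}

The complement of a sparse set is sparse.

In a bipartition of the vertices of a graph $Q$, an edge is \emph{uncut} if its endvertices are on the same side. Problem {\sc Min-UnCut} asks for a bipartition with the least number $\uncut(Q)$ of uncut edges. The following two results are used only in the corollaries of Section~\ref{se:complexity}.

\begin{fact}[Bonnet~\cite{bonnet}]\label{fa:bonnet}
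For every fixed $r>1$, it is NP-hard to approximate the carving-width within a factor $r$, even for cubic bipartite graphs.
\end{fact}

\begin{fact}[OpenAI~\cite{openai}]\label{fa:uncut}
For every fixed $r>1$, it is NP-hard to approximate {\sc Min-UnCut} within a factor $r$, even for simple unweighted graphs.
\end{fact}

\section{Drawings from Cluster Hierarchies}\label{se:upper}

In this section and in the next one, $R$ is an $n$-vertex graph of maximum degree at most three, and $T$ is a set of $t\geq 2$ terminals, each of degree at most two. We set $N=n^2$.

\subsection{The graph $H(R,T)$}

A \emph{wall} with $p$ ports has vertices $u_{ij}$ and $v_{ij}$, for $1\leq i,j\leq p$. Its edges are $(u_{ij},v_{ij})$ for all $i,j$, $(v_{ij},u_{i+1,j})$ for $i<p$, and $(v_{ij},u_{i,j+1})$ for $j<p$. In other words, it is the $p\times p$ grid with each vertex split into an upper-left and a lower-right half. It is planar and has maximum degree at most three.

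The \emph{ports} are $u_{11},\dots,u_{1p}$. They have degree at most two, and the wall has a planar drawing with the ports on a horizontal line and everything else below it. The vertices with first index $i$ form a path, called a \emph{row}, and those with second index $j$ form a path, called a \emph{column}. The rows are pairwise disjoint, the columns are pairwise disjoint, and every row meets every column.

We call \emph{points} the $t^3$ elements of $T\times T\times T$. A \emph{line} is a set of $t$ points obtained by fixing two coordinates and leaving the third one \emph{free}. There are $3t^2$ lines, and each point is on three of them. Graph $H=H(R,T)$ is constructed in two steps.

\begin{itemize}
\item For each line $\Lambda$, take $N$ disjoint copies of $R$. In each of them, give the copy of a vertex $v$ an \emph{address} in $V(R)^3$: the address has $v$ in the free coordinate of $\Lambda$ and agrees with $\Lambda$ in the other two. Each point is the address of exactly $3N$ copies of terminals, which we call its \emph{pins}.
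\item For each point, take a wall with $3N$ ports. Join the ports to the pins of the point by a perfect matching, whose edges we call \emph{links}.
\end{itemize}

Graph $H$ has maximum degree at most three, and
\begin{equation}\label{eq:size}
|V(H)|=3t^2Nn+18t^3N^2\leq 21t^3N^2 .
\end{equation}

\subsection{A drawing with few crossings}

We first derive a balanced hierarchy from an inclusion tree of $R$. For $P\subseteq V(R)$, let $t(P)=|P\cap T|$.

\begin{lemma}\label{le:partitions}
Suppose that $\cw(R)\leq c$, and let $L=\lceil\log_{3/2}t\rceil$. There exist partitions $\mathcal P_0=\{V(R)\},\mathcal P_1,\dots,\mathcal P_L$ of $V(R)$ such that:
\begin{itemize}
\item[(i)] each part of $\mathcal P_{j-1}$ is the union of at most two parts of $\mathcal P_j$;
\item[(ii)] each part contains a terminal, and each part of $\mathcal P_L$ contains exactly one;
\item[(iii)] $\delta_R(P)\leq jc$, for each $P\in\mathcal P_j$; and
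\item[(iv)] $\sum_{P\in\mathcal P_j}t(P)^2\leq(5/9)^jt^2+t$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a binary inclusion tree of width at most $c$. To obtain $\mathcal P_j$ from $\mathcal P_{j-1}$, keep each part with one terminal, and split each part $P$ with $s\geq2$ terminals as follows.

Walk down from the root, always moving to a child that contains the most terminals of $P$. Stop at the first cluster $X$ that contains at most $2s/3$ of them. Such a cluster exists, since a leaf contains at most one. The parent of $X$ contains more than $2s/3$ terminals of $P$, so $X$ contains more than $s/3$. Replace $P$ with $P\cap X$ and $P\setminus X$. Each of them has between $s/3$ and $2s/3$ terminals and is left by at most $\delta(P)+\delta(X)\leq\delta(P)+c$ edges.

This gives (i), (iii), and the first half of (ii). A part of $\mathcal P_j$ with at least two terminals results from $j$ splits, so it has at most $(2/3)^jt$ terminals. Hence $\mathcal P_L$ has no such part.

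Finally, a split replaces the term $s^2$ with two terms whose sum is at most $(1/9+4/9)s^2$. Thus the parts with at least two terminals contribute at most $(5/9)^jt^2$ to the sum in (iv). The other parts contribute at most $t$.
\end{proof}

The next proof draws a clustered graph as in~\cite[Theorem~1]{relaxing}, that is, with the vertices in convex position and each cluster consecutive.

\begin{theorem}\label{th:upper}
There exists an absolute constant $K\geq 1$ such that, if $\cw(R)\leq c$ and $c\geq1$, then
\[
\nu(H(R,T))\leq K\,c^2t^4N^2 .
\]
\end{theorem}

\begin{proof}
Let $H^\circ$ be obtained from $H$ by contracting the wall of each point to a single vertex, called a \emph{hub}, whose address is that point. We first draw $H^\circ$.

\medskip\noindent{\bf The clusters.}
Take the partitions of Lemma~\ref{le:partitions}. A \emph{$j$-cell} is the set of vertices of $H^\circ$ with address in $P_1\times P_2\times P_3$, for some $P_1,P_2,P_3\in\mathcal P_j$. There is one $0$-cell, and each $(j-1)$-cell is the union of at most eight $j$-cells. There are $t^3$ $L$-cells, and each contains exactly one hub, together with all its pins. A \emph{block} is the intersection of an $L$-cell with the vertex set of one copy of $R$.

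Any two cells or blocks are nested or disjoint. Hence the vertices have a linear order in which every cell and every block is consecutive. Place them in this order on a circle, in general position, and draw the edges as straight-line segments. The endvertices of two crossing edges alternate in the order, so the following holds.

\begin{quote}
$(\ast)$ If both endvertices of an edge $f$ are in a cell or block $I$, then every edge crossing $f$ has an endvertex in $I$.
\end{quote}

An edge of a copy of $R$ is \emph{inner} if its endvertices are in the same block, and \emph{outer} otherwise. The endvertices of an outer edge are in distinct $L$-cells. Its \emph{level} is the least $j$ such that they are in distinct $j$-cells. Let
\[
D_j=\sum_{\kappa}\delta_{H^\circ}(\kappa)^2,
\]
where the sum is over the $j$-cells $\kappa$.

\medskip\noindent{\bf Crossings on inner edges.}
There are at most $3t^2N\cdot 3n/2$ inner edges. A block has at most $n$ vertices, each of degree at most three. By $(\ast)$, an inner edge is crossed at most $3n$ times. This gives at most $14n^2t^2N=14t^2N^2$ crossings.

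\medskip\noindent{\bf Crossings between outer edges.}
Suppose that two outer edges $e$ and $f$ cross, that $f$ has level $j$, and that $e$ has level at most $j$. Both endvertices of $f$ are in one $(j-1)$-cell $\kappa$. By $(\ast)$, edge $e$ has an endvertex in $\kappa$. Hence each of $e$ and $f$ leaves a $j$-cell $\kappa'$ contained in $\kappa$. For a fixed $j$, the number of such pairs is at most
\[
\sum_{\kappa}\Big(\sum_{\kappa'\subseteq\kappa}\delta(\kappa')\Big)^2\leq 8D_j ,
\]
by the Cauchy--Schwarz inequality.

\medskip\noindent{\bf Crossings on links.}
Two links do not cross: either they share their hub, or they lie in distinct $L$-cells and $(\ast)$ applies. An outer edge that crosses a link leaves the $L$-cell $\kappa$ of that link. This gives at most
\[
\sum_\kappa 3N\,\delta(\kappa)\leq\sum_\kappa\big(9N^2+\delta(\kappa)^2\big)=9t^3N^2+D_L
\]
crossings.

\medskip\noindent{\bf Bounding $D_j$.}
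Let $\kappa$ be the $j$-cell of $P_1\times P_2\times P_3$, and let $t_i=t(P_i)$. No link leaves $\kappa$. Consider a copy of $R$ for a line whose first coordinate is free. It meets $\kappa$ only if the two fixed coordinates of the line are in $P_2$ and $P_3$. In that case $\delta_R(P_1)\leq jc$ of its edges leave $\kappa$. The other two directions are symmetric, so
\[
\delta(\kappa)\leq Njc\,(t_2t_3+t_1t_3+t_1t_2).
\]
Squaring, using $(x+y+z)^2\leq3(x^2+y^2+z^2)$, and summing over the $j$-cells, we get
\[
D_j\leq 9N^2j^2c^2\,|\mathcal P_j|\,\Big(\sum_{P\in\mathcal P_j}t(P)^2\Big)^2 .
\]
By Lemma~\ref{le:partitions}, we have $|\mathcal P_j|\leq\min\{2^j,t\}$, and the last factor is at most $2(25/81)^jt^4+2t^2$. Therefore
\[
D_j\leq 18N^2c^2j^2\big((50/81)^jt^4+t^3\big).
\]
The series $\sum_j j^2(50/81)^j$ converges and $L^3\in O(t)$. Hence $\sum_{j=1}^{L}D_j\in O(c^2t^4N^2)$, and the drawing of $H^\circ$ has $O(c^2t^4N^2)$ crossings.

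\medskip\noindent{\bf Restoring the walls.}
The links of a hub leave it within an angle smaller than $\pi$, so they all meet a short segment close to the hub. Cut them at this segment and delete the hub. In its place put a small planar drawing of the wall, with the ports on a parallel segment. Join each link to its port by a straight line. This adds at most $\binom{3N}{2}$ crossings for each hub, hence $O(t^3N^2)$ in total. Together with~\eqref{eq:size}, this proves the theorem.
\end{proof}

The convergence of the series is the reason for using three coordinates. With two coordinates, the ratio $50/81$ would be replaced by $10/9$.

\section{Lower bounds}\label{se:lower}

In this section we show that $\nu(H)\in\Omega(t^6N^2)$ unless $R$ has a sparse set. This exceeds the bound of Theorem~\ref{th:upper} by a factor of order $(t/c)^2$. We start with a property of the walls.

\begin{lemma}\label{le:wall}
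Let $Z\subseteq V(H)$ contain exactly $k$ of the $3N$ pins of a point. Then, among the links and the wall edges of this point, at least $\min\{k,3N-k\}$ leave $Z$.
\end{lemma}

\begin{proof}
Extend each column by the link at its port. This gives $3N$ disjoint paths, each starting at a pin. Suppose that fewer than $\min\{k,3N-k\}$ of the edges in the statement leave $Z$. Then one of these paths lies entirely in $Z$, and another one lies entirely outside $Z$. Also, some row contains no edge leaving $Z$. This row meets both paths, a contradiction.
\end{proof}

Next, we recall a standard isoperimetric inequality, with its usual proof by canonical paths.

\begin{lemma}\label{le:lines}
Color $\beta t^3$ points black and the others white. For a line $\Lambda$, let $b(\Lambda)$ be the smaller of the numbers of its black points and of its white points. Then $\sum_\Lambda b(\Lambda)\geq\beta(1-\beta)t^3$.
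\end{lemma}

\begin{proof}
For each of the $\beta(1-\beta)t^6$ pairs of a black point $(x_1,x_2,x_3)$ and a white point $(y_1,y_2,y_3)$, consider the sequence
\[
(x_1,x_2,x_3),\quad(y_1,x_2,x_3),\quad(y_1,y_2,x_3),\quad(y_1,y_2,y_3).
\]
One of its steps goes from a black point to a white point of the same line. Such a step determines four of the six coordinates, so it occurs in $t^2$ sequences at most. A line $\Lambda$ contains at most $t\cdot b(\Lambda)$ such steps. Hence $\beta(1-\beta)t^6\leq t^3\sum_\Lambda b(\Lambda)$.
\end{proof}

\begin{theorem}\label{th:lower}
If $\Gamma$ is a drawing of $H(R,T)$ with $\nu(\Gamma)\leq t^6N^2/2592$, then $R$ has a sparse set. Such a set can be computed from $\Gamma$ in polynomial time.
\end{theorem}

\begin{proof}
In the planarization of $\Gamma$, give weight $1$ to the pins and weight $0$ to the other vertices. The total weight is $w=3t^3N$. Fact~\ref{fa:separator} gives sets $A$, $B$, and $S$ with
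\[
|S|\leq\sqrt{8\nu(\Gamma)}\leq t^3N/18 .
\]
Assume that $A$ is at least as heavy as $B$. Then its weight is at least $(w-|S|)/2\geq w/3$ and at most $2w/3$.

Let $Z=A\cap V(H)$. An edge of $H$ that leaves $Z$ corresponds to a path of the planarization from $A$ to $B\cup S$, so it contains a vertex of $S$. Each vertex of $S$ lies on at most three edges of $H$. Hence $\delta_H(Z)\leq t^3N/6$.

Color a point black if at least half of its pins are in $Z$, and white otherwise. A pin is \emph{wrong} if it is in $Z$ and its point is white, or if it is not in $Z$ and its point is black. For each copy $\gamma$ of $R$, let $m_\gamma$ be the number of its wrong pins, and let $X_\gamma\subseteq V(R)$ consist of the vertices whose copy in $\gamma$ belongs to $Z$. By Lemma~\ref{le:wall}, at least $\sum_\gamma m_\gamma$ links and wall edges leave $Z$. Therefore
\begin{equation}\label{eq:budget}
\sum_\gamma\big(\delta_R(X_\gamma)+m_\gamma\big)\leq\delta_H(Z)\leq t^3N/6 .
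\end{equation}

Let $\beta t^3$ be the number of black points. They have $\beta w$ pins. This number differs from the weight of $A$ by at most $\sum_\gamma m_\gamma\leq w/18$. Hence $5/18\leq\beta\leq13/18$, and $\beta(1-\beta)\geq65/324>1/6$. By Lemma~\ref{le:lines}, we have $\sum_\Lambda b(\Lambda)>t^3/6$.

Suppose, for a contradiction, that no set $X_\gamma$ is sparse. If $\gamma$ is a copy for the line $\Lambda$, then
\[
\delta_R(X_\gamma)\geq\min\{|T\cap X_\gamma|,|T\setminus X_\gamma|\}\geq b(\Lambda)-m_\gamma .
\]
There are $N$ copies for each line. So the left-hand side of~\eqref{eq:budget} is at least $N\sum_\Lambda b(\Lambda)>t^3N/6$, a contradiction. Thus a sparse set is found by testing all the sets $X_\gamma$.
\end{proof}

\section{Complexity}\label{se:complexity}

We first deal with cubic graphs, and then with graphs of unrestricted degree.

\subsection{Triconnected cubic graphs}

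We can afford to lose constant factors and to spend a constant number of crossings on each vertex. This makes it easy to turn $H$ into a triconnected cubic graph.

\begin{lemma}\label{le:cubic}
Let $H$ be a graph with at least two vertices and maximum degree at most three. A triconnected cubic graph $H^*$ can be constructed in polynomial time such that:
\begin{itemize}
\item[(i)] $|V(H^*)|\leq21|V(H)|$ and $\nu(H^*)\leq4000\,\nu(H)$; and
\item[(ii)] any drawing of $H^*$ can be transformed in polynomial time into a drawing of $H$ with no more crossings.
\end{itemize}
\end{lemma}

\begin{proof}
Choose one vertex in each connected component of $H$ and join the chosen vertices by a path. The resulting graph $H_1$ is connected and has maximum degree at most five. Also, $\cro(H_1)=\cro(H)$, since each component has an optimal drawing with its chosen vertex on the outer face.

Let $H_2$ consist of three copies of $H_1$, with a triangle on the three copies of each vertex. Its degrees are between three and seven. It is triconnected: after the removal of two vertices, one copy of $H_1$ is intact, and every other remaining vertex is adjacent to it.

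To obtain $H^*$, replace each vertex of $H_2$ of degree $d$ with a cycle of length $d$, and attach its $d$ edges to distinct vertices of the cycle. Then $H^*$ is cubic and has at most $21|V(H)|$ vertices.

Vertex- and edge-connectivity coincide for cubic graphs. So suppose that $H^*$ has a cut with at most two edges. The cut splits the cycle of some vertex $v$, as otherwise it would be a cut of $H_2$. Hence it consists of two edges of this cycle. Since $H_2-v$ is connected, all the other cycles are on the same side of the cut. Each vertex of the cycle of $v$ is joined to one of them by an edge that is not in the cut, a contradiction. Thus $H^*$ is triconnected.

For (i), take an optimal drawing of $H_1$. Replace each edge with three parallel curves, and each vertex with a small disk containing the at most $21$ vertices of $H^*$ that arise from it. Inside the disk, complete the at most $63$ edges incident to these vertices by straight-line segments. This shows that $\cro(H^*)\leq9\cro(H)+63^2|V(H)|$, and (i) follows.

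For (ii), keep the edges of $H$ in the first copy of $H_1$. At most three of them are attached to each cycle of this copy. From each such cycle keep only a minimal path containing their endvertices, or a single vertex if there are none. The result is a subdivision of $H$. Restrict the drawing to it, suppress the subdivision vertices, and cut off the loops of any edge that crosses itself.
\end{proof}

We can now prove our main theorem.

\begin{theorem}\label{th:main}
Let $\rho\geq1$ be a non-decreasing function. Suppose that a polynomial-time algorithm draws every triconnected cubic graph $G$ with at most $\rho(|V(G)|)\cdot\nu(G)$ crossings. Then a polynomial-time algorithm computes, for every cubic graph $Q$ with $q$ vertices, a binary inclusion tree of width
\[
O\Big(\sqrt{\rho(10^5q^7)}\Big)\cdot\cw(Q).
\]
\end{theorem}

\begin{proof}
Let $c=\cw(Q)$, and note that $c\geq3$. Set
\[
r=\rho(10^5q^7)\qquad\text{and}\qquad\lambda=c\sqrt{2592\,K\,(4000r+1)},
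\]
where $K$ is the constant of Theorem~\ref{th:upper}. We construct a tree of width at most $\lambda+3$. The algorithm does not need to know $c$, $r$, or $\lambda$.

\medskip\noindent{\bf The instance of a cluster.}
Consider a set $Y\subseteq V(Q)$ with $t=\delta_Q(Y)\geq2$. Let $R$ be obtained from $Q$ by subdividing once each edge that leaves $Y$. Let $T$ be the set of the $t$ subdivision vertices. Each terminal has exactly one neighbor in $Y$.

We claim that $\cw(R)\leq c$. In an optimal tree for $Q$, replace each leaf $v\in Y$ with a subtree that starts from $\{v\}$ and adds the terminals adjacent to $v$ one at a time. Each cluster of this subtree is left by at most three edges. For the other clusters the number of leaving edges does not change. This proves the claim.

Construct $H=H(R,T)$ and the graph $H^*$ of Lemma~\ref{le:cubic}. We have $t\leq3q/2$ and $|V(R)|\leq5q/2$. By~\eqref{eq:size}, graph $H^*$ has at most $441t^3N^2\leq10^5q^7$ vertices. Run the given algorithm on $H^*$, and transform its output into a drawing $\Gamma$ of $H$. By Lemma~\ref{le:cubic} and Theorem~\ref{th:upper},
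\begin{equation}\label{eq:gap}
\nu(\Gamma)\leq r\,\nu(H^*)+|V(H)|\leq(4000r+1)\,Kc^2t^4N^2=\frac{\lambda^2t^4N^2}{2592}.
\end{equation}
Call $Y$ \emph{good} if $t\geq2$ and $\nu(\Gamma)\leq t^6N^2/2592$. This can be tested in polynomial time. By~\eqref{eq:gap}, and since $\lambda\geq2$, every set $Y$ with $\delta_Q(Y)\geq\lambda$ is good.

\medskip\noindent{\bf Splitting a cluster.}
We construct the tree top-down, starting from $V(Q)$. Let $Y$ be a cluster with at least two vertices.

{\bf Case 1:} $Y$ is not good. Pick any $v\in Y$, and split $Y$ into $\{v\}$ and $Y\setminus\{v\}$. Since $\delta_Q(Y)<\lambda$, each of the two sets is left by at most $\lambda+3$ edges.

{\bf Case 2:} $Y$ is good. Compute a sparse set $X$ of $R$ by Theorem~\ref{th:lower}, and split $Y$ into $Y_1=Y\cap X$ and $Y_2=Y\setminus X$. An edge of $R$ that leaves $Y_1$ either leaves $X$ or joins $Y$ to a terminal in $X$. Hence
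\[
\delta_Q(Y_1)=\delta_R(Y_1)\leq\delta_R(X)+|T\cap X|<|T\setminus X|+|T\cap X|=\delta_Q(Y).
\]
The same argument, applied to the complement of $X$, gives $\delta_Q(Y_2)<\delta_Q(Y)$. In particular, neither $Y_1$ nor $Y_2$ is equal to $Y$, so both are non-empty.

No edge leaves $V(Q)$. By induction, every cluster is left by at most $\lambda+3$ edges. The algorithm performs $q-1$ splits, each in polynomial time.
\end{proof}

Theorem~\ref{th:main} and Fact~\ref{fa:bonnet} imply the following.

\begin{corollary}\label{co:cubic}
Let $r\geq1$ be any constant. Unless P $=$ NP, no polynomial-time algorithm draws every triconnected cubic graph $G$ with at most $r\cdot(\cro(G)+|V(G)|)$ crossings. In particular, unless P $=$ NP, the crossing number has no polynomial-time approximation algorithm with constant ratio, even for these graphs.
\end{corollary}

Theorem~\ref{th:main} is also informative for ratios that are not constant. A ratio $o(\log n)$ for the crossing number of cubic graphs would give a ratio $o(\sqrt{\log n})$ for their carving-width. This would improve on the $O(\sqrt{\log n})$ ratio that follows from~\cite{arv,fhl}.

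The reduction uses the drawing returned by the algorithm. For algorithms that only return a number, we get the same conclusion under a stronger assumption.

\begin{corollary}\label{co:value}
Let $r\geq1$ be any constant. Unless NP $=$ coNP, no polynomial-time algorithm computes, for every triconnected cubic graph $G$, a number $a(G)$ with $\cro(G)\leq a(G)\leq r\cdot(\cro(G)+|V(G)|)$.
\end{corollary}

\begin{proof}
Suppose that such an algorithm exists. In the proof of Theorem~\ref{th:main}, call $Y$ good if $t\geq 2$ and $a(H^*)+|V(H)|\leq t^6N^2/2592$. As in~\eqref{eq:gap}, every $Y$ with $\delta_Q(Y)\geq\lambda$ is good. If $Y$ is good, then a sparse set exists by Theorem~\ref{th:lower}, since $\cro(H)\leq\cro(H^*)\leq a(H^*)$. So in Case~2 we can guess a set and verify that it is sparse.

This gives a non-deterministic polynomial-time procedure with at least one successful run. Every successful run returns a tree of width at most $\lambda+3\in O(\sqrt r)\cdot\cw(Q)$. By Fact~\ref{fa:bonnet}, satisfiability can be decided in polynomial time with the help of any such trees. Hence unsatisfiability is in NP.
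\end{proof}

\subsection{Other crossing numbers}

Our second reduction is built from a graph that also appears in~\cite[Theorem~7]{relaxing}, namely $K_5$ minus an edge, with each edge replaced by a bundle of parallel paths. Each copy of this graph has two flips, which we read as a Boolean variable, as in~\cite[Theorem~4]{relaxing}. We express the constraints by single edges. Their mutual crossings are negligible, so they play the role of the clusters in a drawing where region-region crossings are tolerated.

\begin{theorem}\label{th:uncut}
Let $Q$ be a graph with $m\geq1$ edges, and let $W\geq m$ be an integer. A graph $G$ can be constructed, in time polynomial in $W$ and in the size of $Q$, such that
\[
W\cdot\uncut(Q)\ \leq\ \iocr(G)\ \leq\ \cro(G)\ \leq\ W\cdot\uncut(Q)+m^2 .
\]
Also, from a drawing of $G$ with $k$ odd pairs, a bipartition of $Q$ with at most $k/W$ uncut edges can be computed in polynomial time.
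\end{theorem}

\begin{proof}
Let $V(Q)=\{1,\dots,q\}$. The \emph{frame} $F$ consists of a cycle $C=(x_1,y_1,z_1,\dots,x_q,y_q,z_q)$ and, for each $i$, of two vertices $a_i$ and $b_i$, both adjacent to $x_i$, $y_i$, and $z_i$. To obtain $G$, replace each edge of $F$ with a \emph{bundle} of $W$ internally disjoint paths of length two. Then, for each edge $(i,j)$ of $Q$ with $i<j$, add the \emph{light} edge $(a_i,b_j)$.

\medskip\noindent{\bf Upper bound.}
Fix an optimal bipartition of $Q$. Draw $F$ without crossings on the sphere, as follows. If $i$ is on the first side, put $a_i$ inside $C$ and $b_i$ outside $C$. Otherwise, do the opposite.

Let $f_1$ and $f_2$ be the two faces incident to edge $(z_q,x_1)$. Each vertex $a_i$ or $b_i$ is incident to exactly one of them. Vertices $a_i$ and $b_j$ are incident to the same one if and only if $i$ and $j$ are on different sides. In this case, draw the light edge $(a_i,b_j)$ in that face. Otherwise, draw it through $f_1$ and $f_2$, crossing $(z_q,x_1)$ once.

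Both faces are disks, so we can ensure that two light edges cross at most once in each of them. Finally, draw each bundle along its edge of $F$. The number of crossings is at most $W\cdot\uncut(Q)+2\binom m2$.

\medskip\noindent{\bf Lower bound.}
Consider a drawing of $G$ with $k$ odd pairs. Let $k_1$ be the number of odd pairs made of two bundle edges, and let $k_2$ be the number of those made of a bundle edge and a light edge. Select one path from each bundle, independently and uniformly at random. Let $\sigma_1$ be the number of odd pairs made of two selected edges, and let $\sigma_2$ be the number of those made of a selected edge and a light edge.

Two independent bundle edges are both selected with probability at most $1/W^2$. Hence the expectation of $m\sigma_1+\sigma_2$ is at most $mk_1/W^2+k_2/W\leq k/W$. By the method of conditional expectations, we find in polynomial time a selection with
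\[
m\sigma_1+\sigma_2\leq k/W .
\]
If $\sigma_1\geq1$, then $m\leq k/W$, and any bipartition will do.

Suppose that $\sigma_1=0$. The selected paths form a drawing of $F$ in which any two independent edges cross an even number of times. The closed curve representing $C$ induces a two-coloring of the rest of the plane. Two points have different colors if and only if a curve between them crosses $C$ an odd number of times.

We claim that $a_i$ and $b_i$ have different colors, for each $i$. Join them by any curve $\zeta$ in general position. Then $\zeta$, the cycle $C$, and the six edges of $F$ incident to $a_i$ or $b_i$ form a drawing of a subdivision of $K_5$, with branch vertices $a_i,b_i,x_i,y_i,z_i$. Two independent edges of this $K_5$ other than $\zeta$ correspond to vertex-disjoint paths of $F$, so they cross an even number of times. The three edges independent of $\zeta$ form $C$. By Fact~\ref{fa:k5}, curve $\zeta$ crosses $C$ an odd number of times. This proves the claim.

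Assign each $i$ to a side according to the color of $a_i$. If an edge $(i,j)$ with $i<j$ is uncut, then $a_i$ and $b_j$ have different colors. So the light edge $(a_i,b_j)$ crosses some selected edge along $C$ an odd number of times. These two edges are independent, since $C$ contains neither $a_i$ nor $b_j$. Hence at most $\sigma_2\leq k/W$ edges are uncut.
\end{proof}

\begin{corollary}\label{co:variants}
Let $\varphi$ be a graph parameter with $\iocr(G)\leq\varphi(G)\leq\cro(G)$ for every $G$. Let $r\geq 1$ and $0<\varepsilon\leq1$ be constants. If $\varphi$ can be approximated within a factor $r$ in polynomial time, then {\sc Min-UnCut} can be approximated within a factor $(1+\varepsilon)r$. Consequently, it is NP-hard to approximate $\varphi$ within any constant factor.
\end{corollary}

\begin{proof}
Bipartite graphs are recognized in polynomial time, so assume that $\uncut(Q)\geq1$. Apply Theorem~\ref{th:uncut} with $W=\lceil m^2/\varepsilon\rceil$. Then
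\[
\uncut(Q)\leq\varphi(G)/W\leq(1+\varepsilon)\uncut(Q).
\]
So an estimate of $\varphi(G)$ gives an estimate of $\uncut(Q)$. Likewise, a drawing with at most $r\varphi(G)$ odd pairs gives a bipartition with at most $(1+\varepsilon)r\cdot\uncut(Q)$ uncut edges. The last statement follows from Fact~\ref{fa:uncut}.
\end{proof}

\section{Open Problems}\label{se:conclusions}

We proved that the crossing number has no constant-factor approximation algorithm unless P $=$ NP, even for triconnected cubic graphs and even if the vertices are counted together with the crossings.

Some questions remain. First, what is the best achievable ratio as a function of $n$? By Theorem~\ref{th:main}, hardness within $\log^{\alpha}n$ for the carving-width of cubic graphs would give hardness within $\Omega(\log^{2\alpha}n)$ for their crossing number. Second, our reduction for cubic graphs calls the drawing algorithm many times. A many-one reduction would replace the assumption NP $\neq$ coNP of Corollary~\ref{co:value} with P $\neq$ NP. Third, both of our constructions are far from planar. Do the graphs that become planar after the removal of one edge admit a constant ratio that does not depend on their maximum degree?

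\begin{thebibliography}{99}

\bibitem{ams} C.~Amb\"uhl, M.~Mastrolilli, and O.~Svensson. Inapproximability results for maximum edge biclique, minimum linear arrangement, and sparsest cut. \emph{SIAM J. Comput.}, 40(2):567--596, 2011.

\bibitem{relaxing} P.~Angelini, G.~Da~Lozzo, G.~Di~Battista, F.~Frati, M.~Patrignani, and V.~Roselli. Relaxing the constraints of clustered planarity. arXiv:1207.3934, 2012.

\bibitem{arv} S.~Arora, S.~Rao, and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM}, 56(2), 2009.

\bibitem{bl} S.~N. Bhatt and F.~T. Leighton. A framework for solving VLSI graph layout problems. \emph{J. Comput. Syst. Sci.}, 28(2):300--343, 1984.

\bibitem{bonnet} \'E.~Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558, 2026.

\bibitem{cabello} S.~Cabello. Hardness of approximation for crossing number. \emph{Discrete Comput. Geom.}, 49(2):348--358, 2013.

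\bibitem{cm} S.~Cabello and B.~Mohar. Crossing number and weighted crossing number of near-planar graphs. \emph{Algorithmica}, 60(3):484--504, 2011.

\bibitem{chm} M.~Chimani, P.~Hlin\v{e}n\'y, and P.~Mutzel. Vertex insertion approximates the crossing number of apex graphs. \emph{European J. Combin.}, 33(3):326--335, 2012.

\bibitem{hanani} Ch.~Chojnacki (H.~Hanani). \"Uber wesentlich unpl\"attbare Kurven im dreidimensionalen Raume. \emph{Fund. Math.}, 23:135--142, 1934.

\bibitem{ct} J.~Chuzhoy and Z.~Tan. A subpolynomial approximation algorithm for graph crossing number in low-degree graphs. In \emph{Proc. STOC}, 2022.

\bibitem{egs} G.~Even, S.~Guha, and B.~Schieber. Improved approximations of crossings in graph drawings and VLSI layout areas. \emph{SIAM J. Comput.}, 32(1):231--252, 2002.

\bibitem{fhl} U.~Feige, M.~Hajiaghayi, and J.~R. Lee. Improved approximation algorithms for minimum weight vertex separators. \emph{SIAM J. Comput.}, 38(2):629--657, 2008.

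\bibitem{gj} M.~R. Garey and D.~S. Johnson. Crossing number is NP-complete. \emph{SIAM J. Algebraic Discrete Methods}, 4(3):312--316, 1983.

\bibitem{hlineny} P.~Hlin\v{e}n\'y. Crossing number is hard for cubic graphs. \emph{J. Combin. Theory Ser. B}, 96(4):455--471, 2006.

\bibitem{vk} E.~R. van Kampen. Komplexe in euklidischen R\"aumen. \emph{Abh. Math. Sem. Univ. Hamburg}, 9:72--78, 1933.

\bibitem{leighton} F.~T. Leighton. \emph{Complexity Issues in VLSI}. MIT Press, 1983.

\bibitem{lr} T.~Leighton and S.~Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \emph{J. ACM}, 46(6):787--832, 1999.

\bibitem{lt} R.~J. Lipton and R.~E. Tarjan. A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.}, 36(2):177--189, 1979.

\bibitem{openai} OpenAI. Constant-factor hardness of Min-UnCut. Preprint, \texttt{github.com/openai/math}, September 2026.

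\bibitem{pt} J.~Pach and G.~T\'oth. Which crossing number is it anyway? \emph{J. Combin. Theory Ser. B}, 80(2):225--246, 2000.

\bibitem{pss} M.~J. Pelsmajer, M.~Schaefer, and D.~\v{S}tefankovi\v{c}. Crossing numbers of graphs with rotation systems. \emph{Algorithmica}, 60(3):679--702, 2011.

\bibitem{rs} N.~Robertson and P.~D. Seymour. Graph minors. XIII. The disjoint paths problem. \emph{J. Combin. Theory Ser. B}, 63(1):65--110, 1995.

\bibitem{schaefer} M.~Schaefer. The graph crossing number and its variants: A survey. \emph{Electron. J. Combin.}, Dynamic Survey DS21, ninth edition, 2026.

\bibitem{st} P.~D. Seymour and R.~Thomas. Call routing and the ratcatcher. \emph{Combinatorica}, 14(2):217--241, 1994.

\end{thebibliography}
\end{document}
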